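\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\hn}[1]{\mathcal{H}_{#1}}
\newcommand{\xt}{X_3^{-\N}}
\newcommand{\Tok}{\mathcal{T}}
\newcommand{\code}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}

\title{Conjugacy of sofic shifts is undecidable: the one-sided case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely presented group. To each word $w$ in its generators we attach, effectively, a mixing one-sided sofic shift $Y(w)$, in such a way that $Y(w)$ and $Y(w')$ are topologically conjugate exactly when $w=w'$ in $\Gamma$. Hence conjugacy of one-sided sofic shifts is undecidable, even when one of the two shifts is fixed. For one-sided shifts of finite type, conjugacy is decidable by a theorem of Williams.

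The main tool is the algorithm of Bleak, Cameron and Olukoya which decomposes an automorphism of the one-sided full shift using only quotients of its own transducer.

We also deduce that conjugacy of sofic tree-shifts is undecidable in every arity.
\end{abstract}

\section{Introduction}

In this article we prove that no algorithm decides whether two one-sided sofic shifts are topologically conjugate. We do so by showing that this problem contains the word problem of every finitely presented group.

Fix a finite alphabet $\Sigma$. A \emph{one-sided sofic shift} over $\Sigma$ is the set of label sequences of the singly infinite paths in a finite directed graph whose edges are labelled by $\Sigma$, together with the shift map. Two such systems are \emph{conjugate} if there is a homeomorphism between them which commutes with the shift. When all edges have different labels, the system is a shift of finite type.

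For shifts of finite type the one-sided conjugacy problem was solved in 1973 by Williams \cite{Williams}: one amalgamates the vertices of each graph for as long as possible and compares the results. Boyle, Franks and Kitchens \cite{BFK} used amalgamations to study automorphisms, and Aubrun and B\'eal \cite{ABfinite} extended the decision procedure to tree-shifts of finite type; see \cite{BBG} for a recent account. The sofic case was studied by Fujiwara \cite{Fujiwara}, and its classification problem is the subject of Section~21 of Boyle's list of open problems \cite{Boyle}. Jalonen and Kari \cite[Section 4.3]{JK} record its decidability as open.

The closest negative result that we know is also in \cite{JK}. It says that one cannot decide whether two shifts of finite type over an alphabet $\Sigma\times\Sigma$ are conjugate by a map of the special form $\phi\times\phi$. In another direction, Li \cite{Li} shows that conjugacy of arbitrary transitive one-sided subshifts is not a treeable Borel equivalence relation. Our main result concerns sofic shifts and puts no restriction on the conjugacy.

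\begin{theorem}\label{thm:main}
Let $\Gamma=\langle A\mid R\rangle$ be a finitely presented group and let $F$ be the free group on $A$. There is an algorithm which computes, from $w\in F$, a labelled graph presenting a mixing one-sided sofic shift $Y(w)$, over an alphabet independent of $w$, with the following property. The shifts $Y(w)$ and $Y(w')$ are conjugate if and only if $w$ and $w'$ represent the same element of $\Gamma$.
\end{theorem}

Together with the Novikov--Boone theorem, this settles the decision problem.

\begin{theorem}\label{thm:undecidable}
There is a mixing one-sided sofic shift $Y_0$ such that no algorithm decides whether a given mixing one-sided sofic shift is conjugate to $Y_0$. More precisely, this problem is $\Sigma^0_1$-complete.
\end{theorem}

The same conclusion follows for the sofic tree-shifts of \cite{ABsofic}.

\begin{cor}\label{cor:trees}
For every $d\ge1$, conjugacy of sofic tree-shifts on the rooted $d$-ary tree is undecidable.
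\end{cor}

Our arguments say nothing about conjugacy of two-sided shifts.

Here is an outline of the proof. Bleak, Cameron and Olukoya \cite{BCO} represent an automorphism of a one-sided full shift by a strongly synchronizing transducer, and factor it by removing states from this transducer one step at a time. In contrast to the earlier method of \cite{BFK}, their algorithm never splits a state. So if two pasts lead to the same state of the original transducer, they lead to the same state of every transducer met along the way. This is the idea on which our proof rests, and we recall it in Section~\ref{sec:transducers}.

We apply it to a full shift whose letters are pairs consisting of a digit $0$, $1$ or $2$ and a \emph{mode}. We pass to a sofic quotient by gluing together certain periodic points with the same digits and different modes, along with most of their trees of preimages. An automorphism which descends to the quotient has many coincidences between its states. In Section~\ref{sec:decomposition} we show that these force it to factor into blocks, each preserving the occurrences of one digit, and that after every block the glued points again have the same digits. Thus each class of glued points moves as a single \emph{token}. Section~\ref{sec:sofic} turns the existence of such an automorphism, with prescribed action in two of the modes, into a conjugacy problem.

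Tokens which share a mode cannot collide. In Section~\ref{sec:word} we use this to build a sliding token puzzle, in the spirit of \cite{HD}, in which two tokens can travel round a given pair of loops exactly when that pair lies in Mihailova's subgroup of $F\times F$ \cite{Mihailova}. A free product inside the automorphism group of the $3$-shift, described in Section~\ref{sec:free}, lets us recover the loop of a token from the action in a single mode.

\section{Shift spaces and transducers}\label{sec:transducers}

In this section we fix notation and prove the step of the decomposition algorithm of \cite{BCO} in the form that we need.

\subsection{Shift spaces}

As in \cite{BCO}, our sequences are infinite to the left; reversing them gives the more usual convention. Thus $\Sigma^{-\N}$ is the set of sequences $x=\ldots x_{-2}x_{-1}x_0$, and the shift $\sigma$ deletes the last letter. For $w\in\Sigma^*$ we write $xw$ for $x$ followed by $w$, and $a^\infty$ denotes a constant sequence. The preimages of a point $x$ in a subshift are the points $x\ell$ of that subshift, where $\ell$ is a letter. Unlike \cite{BCO}, we write maps on the left.

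By the Curtis, Hedlund, Lyndon theorem \cite{Hedlund}, a continuous map $\Phi$ between one-sided subshifts commutes with $\sigma$ exactly when it is a sliding block code: for some $k$, each letter $\Phi(x)_i$ is a fixed function of $x_{i-k+1}\ldots x_i$. We call $k$ a \emph{window length} for $\Phi$.

The \emph{depth} of a locally constant function $f$ on $\Sigma^{-\N}$ is the least $k\ge0$ such that $f(x)$ depends only on the last $k$ letters of $x$. We then regard $f$ as a function on $\Sigma^k$ as well. If $k\geq1$, the \emph{leading relation} of $f$ is the equivalence relation on $\Sigma$ given by
\[
\ell\approx\ell'\quad\Longleftrightarrow\quad f(\ell v)=f(\ell' v)\ \text{ for all }v\in\Sigma^{k-1}.
\]
By minimality of $k$, it has at least two classes.

\subsection{The transducer of an automorphism}

Let $\psi\in\Aut(\Sigma^{-\N},\sigma)$. For $x\in\Sigma^{-\N}$ define $\psi_x\colon\Sigma^*\to\Sigma^*$ by
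\[
\psi(xw)=\psi(x)\psi_x(w).
\]
This map preserves lengths and prefixes, and it has inverse $(\psi^{-1})_{\psi(x)}$. The function $x\mapsto\psi_x$ is locally constant. Its finitely many values are the \emph{states} of $\psi$, and $|\psi|$ denotes their number.

For a state $q=\psi_x$, let $\lambda_q$ be the permutation which $q$ induces on $\Sigma$, and put $q\cdot\ell=\psi_{x\ell}$. This is well defined, since $q(\ell w)=\lambda_q(\ell)\psi_{x\ell}(w)$. These data form the minimal transducer of $\psi$. The transitions $q\cdot\ell$ define its \emph{domain automaton}. Labelling the same edges by their outputs gives its \emph{range automaton}, with transitions
\[
q\circ\ell=q\cdot\lambda_q^{-1}(\ell).
\]
We extend $\circ$ to words in the usual way.

The \emph{range function} of $\psi$ is $r_\psi(y)=\psi_{\psi^{-1}(y)}$. It is locally constant, takes every state as a value, and satisfies $r_\psi(yw)=r_\psi(y)\circ w$. If it has depth $k$, then $q\circ w=r_\psi(w)$ for every state $q$ and every $w\in\Sigma^k$. In the language of \cite{BCO}, the range automaton is synchronizing at level $k$.

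\subsection{Removing a state}

A \emph{colouring} of $\Sigma$ is a partition of $\Sigma$. An automorphism $\psi$ \emph{preserves colours} if $\psi(x)_i$ and $x_i$ always have the same colour. The next lemma and its proof are adapted from \cite[Section 5]{BCO}. We have added the colours, and we keep track of the leading relation.

\begin{lemma}\label{lem:step}
Let $\psi$ be a colour-preserving automorphism with $|\psi|>1$, and let $\approx$ be the leading relation of $r_\psi$. There is a colour-preserving automorphism $h\ne1$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|h\psi|<|\psi|$, and $(h\psi)_x=(h\psi)_y$ whenever $\psi_x=\psi_y$;
\item $h(y)_i\approx y_i$ for all $y$ and $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\mapsto\psi_x$ have depth $k'\ge1$. Two sequences which agree in their last $k'-1$ letters and have different states give states $q\ne q'$ with $q\cdot\ell=q'\cdot\ell$ for all $\ell$. As $q\neq q'$, the permutation $\alpha=\lambda_{q'}\lambda_q^{-1}$ is not the identity. It preserves colours, and
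\[
q\circ\ell=q'\circ\alpha(\ell)\qquad(\ell\in\Sigma).
\]

Write $q_1\equiv_i q_2$ if $q_1\circ w=q_2\circ w$ for all $w\in\Sigma^i$. These relations increase with $i$ and are compatible with $\circ$. The quotients by them form the synchronizing sequence of the range automaton. The relation $\equiv_0$ is equality, and $\equiv_k$ has one class, where $k$ is the depth of $r_\psi$. So there is $j\le k-1$ with $q\not\equiv_j q'$ and $q\equiv_{j+1}q'$. It follows that
\begin{equation}\label{eq:parallel}
q\circ\ell=q'\circ\alpha(\ell)\equiv_j q\circ\alpha(\ell)\qquad(\ell\in\Sigma).
\end{equation}
Since $j\le k-1$, this gives $\ell\approx\alpha(\ell)$ for all $\ell$.

Define a sliding block code $h$ by letting the last letter of $h(y\ell)$ be $\alpha(\ell)$ if $r_\psi(y)\equiv_j q$, and $\ell$ otherwise. Then $h\neq1$, it preserves colours, and (b) holds. Let $B$ be the quotient of the range automaton by $\equiv_j$. Each left-infinite sequence labels exactly one left-infinite path in $B$. By \eqref{eq:parallel}, $\alpha$ permutes parallel edges leaving the class of $q$, so the paths labelled $y$ and $h(y)$ have the same vertices. Hence the same rule with $\alpha^{-1}$ in place of $\alpha$ defines an inverse for $h$.

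The automorphism $h\psi$ is computed by the transducer which has the domain automaton of $\psi$, with output $\alpha\lambda_{q_1}$ at the states $q_1\equiv_jq$ and output $\lambda_{q_1}$ at the other states $q_1$. Therefore $\psi_x$ determines $(h\psi)_x$. In this transducer $q$ and $q'$ have the same transitions and the same output $\lambda_{q'}$, so they give the same state of $h\psi$. This proves (a).
\end{proof}

\section{A free product in $\hn3$}\label{sec:free}

Let $X_3=\{0,1,2\}$, whose elements we call \emph{digits}, and let $\hn3=\Aut(\xt,\sigma)$. In this section we show that three natural subgroups of $\hn3$ generate their free product. Free subgroups and generators of $\hn3$ are studied in \cite{BFK,Ashley}, and we make no claim of novelty for this statement.

For a digit $c$, let $\tau_c$ be the transposition of $X_3$ which fixes $c$. The \emph{$c$-pattern} of $u\in\xt$ is the set $\{i:u_i=c\}$. Let $B_c$ be the group of those $g\in\hn3$ which preserve the $c$-pattern of every sequence and fix the three constant sequences.

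A non-constant, locally constant function on $\xt$ has \emph{type $c$} if its leading relation identifies the two digits other than $c$. A function has at most one type, since its leading relation has at least two classes.

\begin{lemma}\label{lem:pingpong}
Let $1\ne g\in B_c$, and let $f$ have type $c'\ne c$. Then $fg$ has type $c$, and its depth is greater than that of $f$.
\end{lemma}

\begin{proof}
An automorphism with one state is a permutation of the digits, and such a permutation is trivial if it fixes the constant sequences. So $x\mapsto g_x$ has depth $n\ge1$. Apply Lemma~\ref{lem:step} to $\psi=g^{-1}$, with colours $\{c\}$ and $X_3\setminus\{c\}$. The range function of $g^{-1}$ is $x\mapsto(g_x)^{-1}$. As $h\ne1$ preserves colours, part (b) shows that $x\mapsto g_x$ has type $c$.

Let $f$ have depth $k$. For $|w|=k$ we have $fg(xw)=f(g_x(w))$. Hence $fg$ has depth at most $k+n$, and it is unchanged when $\tau_c$ is applied to the $(k+n)$th letter from the end. It remains to see that the depth is exactly $k+n$.

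Choose $x$ and $y$ which agree in their last $n-1$ letters and have $g_x\ne g_y$. Then $g_{x\ell}=g_{y\ell}$ for every digit $\ell$. So $g_x$ and $g_y$ induce different permutations of $X_3$, both fixing $c$, and $g_y(w)$ is always obtained from $g_x(w)$ by applying $\tau_c$ to the first letter. Since $f$ does not have type $c$, there is $v\in X_3^k$ for which applying $\tau_c$ to the first letter changes the value of $f$. With $w=g_x^{-1}(v)$ we get $fg(xw)\ne fg(yw)$, although $xw$ and $yw$ agree in their last $k+n-1$ letters.
\end{proof}

\begin{prop}\label{prop:free}
The subgroup of $\hn3$ generated by $B_0$, $B_1$ and $B_2$ is the free product $B_0*B_1*B_2$.
\end{prop}

\begin{proof}
Let $n\geq1$ and $1\ne g_j\in B_{c_j}$ for $1\le j\le n$, with $c_j\ne c_{j+1}$. Choose $c\ne c_1$, and let $f(u)$ record whether $u_0=c$. Then $f$ has type $c$ and depth $1$. By Lemma~\ref{lem:pingpong}, $fg_1\cdots g_n$ has depth greater than $1$. So $g_1\cdots g_n\ne1$.
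\end{proof}

\section{Decomposing automorphisms which respect a gluing}\label{sec:decomposition}

In this section we glue together some points of a full shift, and we use Lemma~\ref{lem:step} to factor the automorphisms which respect the gluing.

\subsection{Modes and tokens}

\begin{defn}
A \emph{token system} consists of the following data.
\begin{enumerate}
\item An integer $p\ge4$. A \emph{position} is a point $u\in\xt$ with $\sigma^pu=u$.
\item A finite cyclic group $M$ of order at least $4$, written additively. Its elements are called \emph{modes}, and its zero is written $*$.
\item A finite set $\Tok$ of \emph{tokens}, each with a non-empty set $M_t\subseteq M$ of modes. A \emph{configuration} assigns a position to each token. It is \emph{legal} if any two distinct tokens which share a mode have positions in different $\sigma$-orbits.
\item A legal \emph{base configuration} $(u_t)_{t\in\Tok}$. We require that for each digit $a$ there is a token $t$ with $M_t=M$ and $u_t=a^\infty$.
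\end{enumerate}
\end{defn}

Fix a token system. Put $\Sigma=X_3\times M$ and $Z=\Sigma^{-\N}$. We write a point of $Z$ as $(u,\mu)$, where $u$ is its \emph{digit track} and $\mu$ is its \emph{mode track}. Its $c$-pattern is that of $u$.

Colour $\Sigma$ as follows: each set $X_3\times\{m\}$ with $m\ne*$ is a colour, and each of the three letters $(a,*)$ is a colour by itself. Let $G$ be the group of colour-preserving automorphisms of $Z$. An element $\psi\in G$ preserves mode tracks, so for each mode $m$ there is $\psi^{[m]}\in\hn3$ with
\[
\psi(u,m^\infty)=(\psi^{[m]}(u),m^\infty).
\]
Note that $\psi^{[*]}=1$.

Let $S$ be the finite set of points $(\sigma^ju_t,m^\infty)$ with $t\in\Tok$, $m\in M_t$ and $j\ge0$. We call two points
\begin{equation}\label{eq:twins}
x=(\sigma^ju_t,m^\infty),\qquad y=(\sigma^ju_t,m'^{\,\infty})\qquad(m,m'\in M_t,\ m\ne m')
\end{equation}
\emph{twins}. For $x\in S$ there is exactly one letter $\ell$ with $x\ell\in S$, namely the one which continues $x$ periodically.

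\subsection{The gluing map}

Let $u\in\xt$. An index $i$ is \emph{regular} if the word $u_{i-2p+1}\ldots u_i$ has period $p$. It is an \emph{exit} if $u_i=1$ and the preceding $2p$ digits all equal $2$. We shall use three immediate facts.
\begin{itemize}
\item Distinct exits are more than $2p$ apart.
\item A position has no exits.
\item If $i$ is an exit, then none of $i,i+1,i+2,i+3$ is regular.
\end{itemize}

Define a sliding block code $\pi$ from $Z$ to the full shift on the alphabet $X_3\times(M\sqcup\Tok)$, whose letters we call \emph{labels}. We set $\pi(u,\mu)_i=(u_i,\kappa_i)$, where:
\begin{enumerate}[label=(K\arabic*)]
\item $\kappa_i=t$ if $\mu_i=\mu_{i-1}\in M_t$ and the word $u_{i-2p+1}\ldots u_i$ occurs in $u_t$;
\item $\kappa_i=\mu_i+\mu_{i-3}$ if $i-2$ is an exit and $\mu_{i-2}=*$;
\item $\kappa_i=\mu_i$ otherwise.
\end{enumerate}
In (K1) the index $i$ is regular, so (K1) and (K2) exclude each other. The token in (K1) is unique because the base configuration is legal.

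For $z\in Z$ define $\pi_z$ by $\pi(zw)=\pi(z)\pi_z(w)$. A letter can be recovered from its label and the letters before it, so $\pi_z$ is injective.

Rule (K1) glues twins. Rule (K2) supplies some further identifications, which will prevent a transducer from using modes at the start of its window.

\begin{lemma}\label{lem:fibres}
Distinct points $z,z'\in Z$ satisfy $\pi(z)=\pi(z')$ if and only if $z=xw$ and $z'=yw'$, where $x,y$ are twins as in \eqref{eq:twins} and $w,w'$ are possibly empty words with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The words $w$ and $w'$ are equal, with one exception. If $u_t=2^\infty$, $|w|\ge3$ and $w$ begins with $(1,*)$, then their third letters are $(b,n)$ and $(b,n')$ with $n+m=n'+m'$, and their other letters are equal.
\item If $w$ has a first letter $\ell$, then neither $x\ell$ nor $y\ell$ lies in $S$.
\end{enumerate}
\end{lemma}

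\begin{proof}
Suppose that $\pi(z)=\pi(z')$, so that $z=(u,\mu)$ and $z'=(u,\mu')$. Let $J$ be the set of indices at which $\mu$ and $\mu'$ differ. Each $i\in J$ is of one of two kinds.

It is of the \emph{first kind} if the common value $\kappa_i$ is a token. In that case $i-1\in J$. Otherwise $i$ is of the \emph{second kind}, and (K2) applies at $i$ to at least one of the two points. Then $i-2$ is an exit, so (K3) applies at $i-2$ to both points, and $\mu_{i-2}=\mu'_{i-2}=*$. Hence (K2) applies at $i$ to both, and $i-3\in J$.

If $i$ is of the second kind, then $i-5$ is not an exit, so $i-3$ is of the first kind. If $i$ is of the first kind, then $i$ is regular, so $i-3$ is not an exit and $i-1$ is of the first kind too. The tokens $\kappa_i$ and $\kappa_{i-1}$ then share the mode $\mu_{i-1}$, and their positions have a common subword of length $p$. By legality they are equal.

Thus the indices of the first kind form an interval $(-\infty,j]$, on which $z$ and $z'$ are twins $x$ and $y$. An index $i$ of the second kind has $i-3\le j$, and $i-2>j$ because $i-2$ is an exit. So $i=j+3$. Now $j+1$ is an exit exactly when $u_t=2^\infty$ and $u_{j+1}=1$, and (i) follows. If the common letter at $j+1$ continued $x$ periodically, then (K1) would apply there to $z$ but not to $z'$. The same holds with $x$ and $y$ exchanged, which proves (ii).

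Conversely, let $z$ and $z'$ have the stated form, and let $j$ be the index at which $x$ and $y$ end. At indices $i\le j$ both points have $\kappa_i=t$. By (ii), (K1) applies to neither at $j+1$. Beyond $j$, their modes agree except possibly at $j+3$, and then $j+1$ is an exit. In that exceptional case (K2) gives equal labels at $j+3$ by (i). The difference at $j+3$ affects no later label, because $j+4$ is not regular and the next exit is more than $2p$ places after $j+1$. Finally, a mode at an index at most $j$ is used in (K2) only at $j+3$ in the exceptional case. So $\pi(z)=\pi(z')$.
\end{proof}

\begin{defn}
An automorphism $\psi\in G$ is \emph{admissible} if it fixes every point of $S$, and $\psi(z)$ and $\psi(z')$ have the same digit track whenever $\pi(z)=\pi(z')$.
\end{defn}

\begin{lemma}\label{lem:descend}
If $\psi$ is admissible, there is an automorphism $\Psi$ of the subshift $\pi(Z)$ with $\Psi\pi=\pi\psi$.
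\end{lemma}

\begin{proof}
Let $(xw,yw')$ be a pair as in Lemma~\ref{lem:fibres}. Its image is $(x\psi_x(w),y\psi_y(w'))$. The words $\psi_x(w)$ and $\psi_y(w')$ have the same digits, and they have the modes of $w$ and $w'$ respectively. Since $(1,*)$ is a colour by itself, $\psi_x(w)$ begins with $(1,*)$ exactly when $w$ does. So (i) is preserved. Condition (ii) is preserved because $\psi$ is a bijection fixing $S$ pointwise.

There are finitely many such pairs with a given value of $|w|$, so $\psi$ permutes them. Hence $\pi(z)=\pi(z')$ if and only if $\pi\psi(z)=\pi\psi(z')$. The induced bijection $\Psi$ commutes with $\sigma$, and it is a homeomorphism by compactness.
\end{proof}

\subsection{The decomposition}

\begin{theorem}\label{thm:rigid}
Let $\psi$ be admissible. There are digits $c_1,\ldots,c_n$ and elements $b_1,\ldots,b_n$ of $G$, with $\psi=b_n\cdots b_1$, such that:
\begin{enumerate}[label=(\alph*)]
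\item $b_j^{[m]}\in B_{c_j}$ for every $j$ and every mode $m$;
\item for every $j$ and every token $t$, the position
\[
u_t^{j}=(b_j\cdots b_1)^{[m]}(u_t)
\]
is the same for all $m\in M_t$.
\end{enumerate}
The configurations $(u_t^j)_{t\in\Tok}$ are legal, and $u_t^j=u_t$ for all $j$ if $*\in M_t$.
\end{theorem}

The proof occupies the rest of this section. For digits $a,b$ and a mode $n$, put
\[
z_n(a,b)=(2^\infty,(-n)^\infty)\,(1,*)\,(a,*)\,(b,n).
\]
We call the following pairs of points \emph{linked}.
\begin{enumerate}[label=(L\arabic*)]
\item The pairs $x(b,n)$, $y(b,n)$, where $x,y$ are twins with modes $m,m'$, the digit $b$ is arbitrary, and $n\notin\{m,m',*\}$.
\item The pairs $z_n(a,b)$, $z_{n'}(a,b)$, for any digits $a,b$ and modes $n\neq n'$.
\end{enumerate}
Linked points have the same digit track. By Lemma~\ref{lem:fibres}, if $z$ and $z'$ are linked then $\pi(zw)=\pi(z'w)$ for every word $w$.

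We say that $\psi\in G$ is:
\begin{itemize}
\item \emph{blind} if $\psi_z=\psi_{z'}$ for all linked $z,z'$;
\item \emph{normal} if $\psi(z_n(0,b))$ ends in $(b,n)$ for all $b$ and $n$;
\item \emph{$c$-coherent} if $\psi(z)$ and $\psi(z')$ have the same $c$-pattern for all linked $z,z'$;
\item \emph{coherent} if $\psi(z)$ and $\psi(z')$ have the same digit track for all linked $z,z'$.
\end{itemize}
Being $c$-coherent for two values of $c$ is the same as being coherent.

An admissible $\psi$ is coherent by definition. It is blind, because $\psi_z(w)$ and $\psi_{z'}(w)$ have the same digits and the modes of $w$. It is normal, because $\psi(z_n(0,b))$ has the same digit track as $\psi(z_*(0,b))$, which ends in $(b,*)$.

If $\psi$ is blind, then reading a word $w$ in the range automaton from the state $\psi_z=\psi_{z'}$ gives
\begin{equation}\label{eq:blind}
r_\psi(\psi(z)w)=r_\psi(\psi(z')w)\qquad\text{for all linked $z,z'$ and all $w\in\Sigma^*$.}
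\end{equation}
In particular, if $|\psi|>1$, the last letters of $\psi(z)$ and $\psi(z')$ are identified by the leading relation of $r_\psi$.

\begin{lemma}\label{lem:type}
Let $\psi\in G$ be blind and normal. If $|\psi|=1$, then $\psi=1$. If $|\psi|>1$, there is a unique digit $c$, the \emph{type} of $\psi$, such that the classes of the leading relation of $r_\psi$ are
\[
\{c\}\times M\quad\text{and}\quad(X_3\setminus\{c\})\times M.
\]
Moreover, there is $h'\in G$ preserving $c$-patterns such that $h'\psi$ is blind and normal and $|h'\psi|<|\psi|$.
\end{lemma}

\begin{proof}
If $|\psi|=1$ then $\psi$ is a permutation of the letters, and it is trivial by normality. Suppose $|\psi|>1$, and let $\approx$ be the leading relation of $r_\psi$. By normality and \eqref{eq:blind}, we have $(b,n)\approx(b,*)$ for all $b$ and $n$. So $\approx$ comes from an equivalence relation on $X_3$, which has at least two classes.

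Take $h$ from Lemma~\ref{lem:step}. Since $h\ne1$ preserves modes, part (b) of that lemma shows that two different digits are equivalent. This determines $c$, and part (b) also shows that $h$ preserves $c$-patterns. By part (a), $h\psi$ is blind and has fewer states than $\psi$.

For each mode $n$, the three points $z_n(0,b)$ differ only in their last digit. So $h\psi(z_n(0,b))$ ends in $(\rho_n(b),n)$ for a permutation $\rho_n$ of $X_3$. Here $\rho_n$ fixes $c$, and $\rho_*=1$. Let $h'$ be $h$ followed by the permutation of letters $(b,n)\mapsto(\rho_n^{-1}(b),n)$. Then $h'\psi$ is normal. A permutation of the output letters does not change which states are equal, so $h'$ has the required properties.
\end{proof}

The next lemma says that the type can change only at a coherent automorphism.

\begin{lemma}\label{lem:coherent}
Let $\psi$ be blind and normal, of type $c$. If $\psi$ is $c'$-coherent for some $c'\ne c$, then $\psi$ is coherent.
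\end{lemma}

\begin{proof}
Write $r=r_\psi$, let $k\geq 1$ be its depth, and let $\approx$ be its leading relation. If $k=1$ then $|\psi|=2$. By Lemma~\ref{lem:type} we then have $h'\psi=1$, so $\psi$ preserves $c$-patterns. Hence $\psi$ is $c$-coherent, and so coherent. From now on let $k\ge2$.

Two digits are equal if they agree as to whether they equal $c$ and as to whether they equal $c'$. Therefore \eqref{eq:blind} and $c'$-coherence give:
\begin{equation}\label{eq:last}
\text{if $z,z'$ are linked, then $\psi(z)$ and $\psi(z')$ have the same last digit.}
\end{equation}

Apply this to the pairs (L2). Letters of mode $*$ are never changed, so $\psi(z_n(a,b))$ ends in $(a,*)(b,n)$ for all $a$, $b$ and $n$. By \eqref{eq:blind}, for $v\in\Sigma^{k-2}$ the value $r((a,*)(b,n)v)$ does not depend on $n$. As $(a,m)\approx(a,*)$, we conclude that
\begin{equation}\label{eq:two}
r\big((a,m)(b,n)v\big)\ \text{ depends on neither $m$ nor $n$.}
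\end{equation}

Now let $x,y$ be twins with modes $m,m'$, and choose a mode $n\notin\{m,m',*\}$. Let $\ell$ and $\ell'$ be the last letters of $\psi(x)$ and $\psi(y)$. By \eqref{eq:last}, for each digit $b$ there is a digit $b'$ with
\[
\psi(x(b,n))=\psi(x)(b',n),\qquad\psi(y(b,n))=\psi(y)(b',n),
\]
and $b\mapsto b'$ is a permutation of $X_3$. So \eqref{eq:blind} gives
\[
r(\ell(b',n)v)=r(\ell'(b',n)v)\qquad(b'\in X_3,\ v\in\Sigma^{k-2}).
\]
By \eqref{eq:two} the same holds with any other mode in place of $n$. That is, $\ell\approx\ell'$. Also $\psi(x)$ and $\psi(y)$ have the same $c'$-pattern, since $x(b,n)$ and $y(b,n)$ are linked. So $\ell$ and $\ell'$ have the same digit.

Shifts of twins are twins, so $\psi(x)$ and $\psi(y)$ have the same digit track. Every linked pair consists of a pair of twins, followed by at most two common letters of mode $*$ and then one last letter. By \eqref{eq:last}, $\psi$ is coherent.
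\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Repeated use of Lemma~\ref{lem:type} gives blind and normal automorphisms
\[
\psi=\psi^{(0)},\ \psi^{(1)},\ \ldots,\ \psi^{(e)}=1,\qquad\psi^{(i+1)}=h_i\psi^{(i)},
\]
where $\psi^{(i)}$ has type $d_i$, say, and $h_i\in G$ preserves $d_i$-patterns, for $i<e$.

We claim that $\psi^{(i)}$ is $d_i$-coherent for $i<e$, and coherent if $i>0$ and $d_i\ne d_{i-1}$. Indeed $\psi^{(0)}$ is coherent. If $\psi^{(i-1)}$ is $d_{i-1}$-coherent then so is $\psi^{(i)}$. If in addition $d_i\ne d_{i-1}$, then $\psi^{(i)}$ is coherent by Lemma~\ref{lem:coherent}. The claim follows by induction.

In the product $\psi=h_0^{-1}\cdots h_{e-1}^{-1}$, collect maximal runs of factors with the same digit $d_i$. This gives $\psi=b_n\cdots b_1$, where $b_j$ preserves $c_j$-patterns for some digit $c_j$, and each $b_j\cdots b_1$ is coherent. Coherence for the pairs (L1) gives (b).

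If $*\in M_t$, taking $m=*$ in (b) gives $u_t^j=u_t$. This applies to the three tokens at the constant sequences, which have all modes. So each $b_j^{[m]}$ fixes the constant sequences, and (a) follows. Finally, if two tokens share a mode $m$, their positions are moved by the same automorphism $(b_j\cdots b_1)^{[m]}$, so they remain in different orbits.
\end{proof}

\section{From admissible automorphisms to sofic shifts}\label{sec:sofic}

In this section we construct sofic shifts whose conjugacies come from admissible automorphisms with a prescribed action in two modes. Fix a token system, two distinct modes $o_1,o_2\ne*$, and a pair $g=(g_1,g_2)\in\hn3\times\hn3$.

For $s\in S$ and $w\in\Sigma^*$, the \emph{$g$-report} of $(s,w)$ consists of the following items:
\begin{enumerate}
\item the point $s$;
\item the colour of the last letter of $sw$;
\item whether or not $sw\in S$;
\item the last digit of $g_i^{-1}(u)$ if $sw=(u,o_i^\infty)$ for some $i\in\{1,2\}$, and a blank otherwise.
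\end{enumerate}
Number the finitely many possible lists of such items by distinct positive integers, independently of $g$. Let $n_g(s,w)$ be the number of the $g$-report.

Take new symbols $e$, $\#$ and $[s]$ for $s\in S$. The \emph{code words} for $g$ are the words
\[
[s]\ \pi_s(w)\ e^{\,n_g(s,w)}\ \#\qquad(s\in S,\ w\in\Sigma^*).
\]
Let $Y_g$ be the set of left-infinite sequences all of whose finite blocks occur in concatenations of code words.

The labels and the report can be computed by a finite automaton which remembers $s$, a suffix of $sw$ of bounded length, whether $sw\in S$, and whether the mode track of $sw$ is constant. So the code words form a regular language, and $Y_g$ is sofic. A presentation can be computed from local rules for $g_1^{-1}$ and $g_2^{-1}$. For fixed $s$, the words $w=(0,*)$ and $w=(0,*)(0,*)$ have the same report, and so give code words of consecutive lengths. Hence $Y_g$ is mixing. Every block of $\pi(Z)$ occurs in some $\pi_s(w)$, so $\pi(Z)\subseteq Y_g$.

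\begin{prop}\label{prop:coding}
The shifts $Y_g$ and $Y_{g'}$ are conjugate if and only if there is an admissible $\psi$ with $\psi^{[o_i]}=g_i'g_i^{-1}$ for $i=1,2$.
\end{prop}

\begin{proof}
Suppose that $\psi$ exists. Then $\psi(sw)=s\psi_s(w)$, and the $g'$-report of $(s,\psi_s(w))$ equals the $g$-report of $(s,w)$. Take $\Psi$ from Lemma~\ref{lem:descend}, with window length $k$.

Define a sliding block code $\Phi$ on $Y_g$ as follows. It leaves the symbols $e$, $\#$ and $[s]$ unchanged. At a label, it inspects the $k$ symbols ending there. If they are all labels, it applies the local rule of $\Psi$ to them. Otherwise they end in $[s]v$, where $v$ is a word of labels, and it applies the local rule of $\Psi$ to the last $k$ symbols of $\pi(s)v$. Then $\Phi$ replaces each code word $[s]\pi_s(w)e^n\#$ by $[s]\pi_s(\psi_s(w))e^n\#$, which is a code word for $g'$. The same construction with $\Psi^{-1}$ gives an inverse. So $\Phi$ is a conjugacy from $Y_g$ to $Y_{g'}$.

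Conversely, let $\Phi\colon Y_g\to Y_{g'}$ be a conjugacy, and let $k$ be a window length for both $\Phi$ and $\Phi^{-1}$. In either shift, a point ending in $e$ has at most two preimages under $\sigma$. A block ending in $\#$ can be followed by $|S|\geq3$ symbols, and a block ending in a label or in some $[s]$ can be followed by at least $|\Sigma|\ge3$ symbols. The sets of symbols which can follow the successive suffixes of a point are finite and decreasing, so every point not ending in $e$ has at least three preimages. Therefore $\Phi$ preserves the set of places at which $e$ occurs.

Each run of the letter $e$ is followed by $\#$, then by some $[s]$, and then by labels up to the next $e$. Fix a left-infinite concatenation $\xi$ of code words for $g$. It follows that
\[
\Phi\big(\xi\,[s]\,\pi_s(w)\,e^n\#\big)=\Phi(\xi)\,[s']\,\pi_{s'}(w')\,e^n\#,\qquad n=n_g(s,w),
\]
where $|w'|=|w|$ and $n_{g'}(s',w')=n$. So the two reports agree, and in particular $s'=s$. For each $s$, the map $w\mapsto w'$ preserves prefixes, since $\Phi$ commutes with $\sigma$ and $\pi_s$ is injective. By item 2 of the report it preserves the colour of every letter.

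Since $\Phi(\pi(z))$ contains no $e$, it consists of labels. Define a sliding block code $\psi\colon Z\to Z$ by giving $\psi(z)$ the digit track of $\Phi(\pi(z))$ and the mode track of $z$. For $|w|\ge k$, the points $\psi(sw)$ and $sw'$ agree in their last $|w|-k+1$ letters. Given $z\in Z$ and $s\in S$, let $w$ run through the suffixes of $z$. As $|w|\to\infty$ we obtain
\begin{equation}\label{eq:limit}
sw\to z\quad\text{and}\quad sw'\to\psi(z).
\end{equation}
Hence $\psi$ preserves colours. The same construction applied to $\Phi^{-1}$ and $\Phi(\xi)$ produces the word maps $w'\mapsto w$, so by \eqref{eq:limit} it produces an inverse of $\psi$. Thus $\psi\in G$.

Take $z=s$, with $|w|$ a multiple of $p$. Then $sw=s$, so $sw'\in S$ by item 3. As $\sigma^p$ fixes $S$ pointwise, $sw'=s$. So $\psi(s)=s$. By construction the digit track of $\psi(z)$ depends only on $\pi(z)$, and therefore $\psi$ is admissible.

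Finally take $z=(u,o_i^\infty)$ and $s=(0^\infty,o_i^\infty)$. By item 4 and \eqref{eq:limit}, the sequences $(g_i')^{-1}\psi^{[o_i]}(u)$ and $g_i^{-1}(u)$ have the same last digit. This holds for every $u$, and both maps commute with $\sigma$, so $\psi^{[o_i]}=g_i'g_i^{-1}$.
\end{proof}

\section{Simulating the word problem}\label{sec:word}

In this section we build a token system from the presentation $\Gamma=\langle A\mid R\rangle$ and prove the results stated in the introduction. We may assume that $A$ is not empty.

\subsection{Three graphs in a cube}

Following Mihailova \cite{Mihailova}, let
\[
K=\{(w_1,w_2)\in F\times F: w_1=w_2\text{ in }\Gamma\}.
\]
This group is generated by the finitely many pairs $(a,a)$ with $a\in A$ and $(1,\varrho)$ with $\varrho\in R$. Indeed, these generate the diagonal, and conjugating the pairs $(1,\varrho)$ by the diagonal generates the pairs $(1,w)$ with $w=1$ in $\Gamma$.

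Let $\Theta_1$ and $\Theta_2$ be two copies of the bouquet of circles indexed by $A$, with each circle subdivided into seven edges. We identify their fundamental groups, at the central vertex, with $F$. In these graphs every closed path of length at most $6$ is null-homotopic.

Let $\Theta_0$ be a bouquet with one circle for each of the above generators of $K$. Subdivide each circle into sufficiently many edges, and at least three. Then for $i=1,2$ there is a map $f_i\colon\Theta_0\to\Theta_i$ which preserves the central vertex, sends each edge to an edge or a vertex, and sends each circle to a loop representing the $i$th coordinate of its generator. Thus $K$ is the set of pairs $([f_1\omega],[f_2\omega])$, where $\omega$ runs over the loops at the central vertex of $\Theta_0$.

Let $V$ be the disjoint union of the three vertex sets and one further symbol $\diamond$. The \emph{cube} is the set of pairs $\alpha=(L,L')$ of subsets of $V$. We call $L$ and $L'$ the \emph{coordinates} of $\alpha$. Two points are \emph{neighbours} if one is obtained from the other by adding one element to one coordinate.

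For $i=0,1,2$, let $D_i$ be the set of points $(L,L')$ such that $L$ and $L'$ are non-empty and $L\cup L'$ is a single vertex or the pair of ends of an edge of $\Theta_i$. The three sets $D_i$ are disjoint. For each $\alpha=(L,L')\in D_i$ choose a vertex $\nu(\alpha)\in L\cup L'$. Then
\begin{equation}\label{eq:near}
\operatorname{dist}(\nu(\alpha),\nu(\beta))\le2\quad\text{if $\alpha,\beta\in D_i$ share a coordinate,}
\end{equation}
meaning that their first coordinates are equal or their second coordinates are equal. This is because both vertices are within distance $1$ of any element of the common coordinate.

For a vertex $v$ put $\hat v=(\{v\},\{v\})$. We write $\beta_i^0$ for the point $\hat v$, where $v$ is the central vertex of $\Theta_i$. An edge $E=\{v,v'\}$ of $\Theta_i$ gives a path of neighbours in $D_i$,
\begin{equation}\label{eq:edge}
\hat v,\quad(E,\{v\}),\quad(E,E),\quad(E,\{v'\}),\quad\hat v'.
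\end{equation}
Exchanging $v$ and $v'$ reverses this path.

\subsection{Points of the cube as positions}

Order $V$, and put $N=2|V|+3$ and $p=3N+2|V|+2$. For $\alpha=(L,L')$, let $\code\alpha\in\xt$ be the periodic repetition of the word
\[
1\,0^N\,1^N\,2^N\,0\ \,\mathbf{x}\ \mathbf{y}
\]
of length $p$. Here $\mathbf{x}$ and $\mathbf{y}$ are indexed by $V$. The word $\mathbf{x}$ has $1$ at the elements of $L$ and $2$ elsewhere. The word $\mathbf{y}$ has $0$ at the elements of $L'$ and $2$ elsewhere.

\begin{lemma}\label{lem:phase}
Let $c$ be a digit. If $\code\alpha$ and $\sigma^j\code\beta$ have the same $c$-pattern, then $p$ divides $j$. Moreover $\alpha$ and $\beta$ have the same second coordinate if $c=0$, the same first coordinate if $c=1$, and are equal if $c=2$.
\end{lemma}

\begin{proof}
The displayed blocks $0^N$, $1^N$ and $2^N$ are maximal runs, and the rest of each period has length $2|V|+2<N$. So each period contains exactly one run of $c$ of length $N$, at a place independent of the point of the cube. This gives $p\mid j$. The other statements follow from the definitions of $\mathbf{x}$ and $\mathbf{y}$.
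\end{proof}

In particular, distinct points of the cube give positions in distinct orbits, and none of these is constant.

Let $\alpha$ and $\beta$ be neighbours. Then $\code\alpha$ and $\code\beta$ differ in one place in each period, by a transposition $\tau_c$ with $c\in\{0,1\}$. We exchange them by a marker automorphism, of the kind used in \cite{Hedlund,Ashley}. Let $\bar u$ be the shift of $\code\alpha$ which ends at such a place. Call an index $i$ a \emph{site} of $u\in\xt$ if:
\begin{enumerate}[label=(S\arabic*)]
\item for $1\le j\le2p$, we have $u_{i-j}=c$ exactly when $\bar u_{-j}=c$;
\item for $1\le j<p$, we have $u_{i-j}=\bar u_{-j}$.
\end{enumerate}
These conditions are symmetric in $\alpha$ and $\beta$. Let $\theta_{\alpha\beta}\colon\xt\to\xt$ apply $\tau_c$ at every site. For $M'\subseteq M\setminus\{*\}$, let $\theta^{M'}_{\alpha\beta}\colon Z\to Z$ apply $\tau_c$ at those sites of the digit track whose mode lies in $M'$.

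\begin{lemma}\label{lem:swap}
The maps $\theta_{\alpha\beta}$ and $\theta_{\alpha\beta}^{M'}$ are their own inverses, and they lie in $B_c$ and $G$ respectively. The map $\theta_{\alpha\beta}$ exchanges $\sigma^j\code\alpha$ and $\sigma^j\code\beta$ for every $j$, and it fixes all other positions.
\end{lemma}

\begin{proof}
Both maps preserve $c$-patterns, and so preserve (S1). Suppose that two indices satisfying (S1) were at distance $d$, with $0<d<p$. Then the $c$-patterns of $\bar u$ and $\sigma^d\bar u$ would agree on $p$ consecutive places, and so everywhere, contrary to Lemma~\ref{lem:phase}. Hence, at an index satisfying (S1), none of the digits inspected in (S2) is changed. So both maps preserve the set of sites, and they are their own inverses.

If a position $u$ has a site $i$, then $u_i=u_{i-p}\ne c$ by (S1). By (S2), $u$ is a shift of $\code\alpha$ or of $\code\beta$. The sites of these two sequences are exactly the places at which they differ. The remaining assertions follow.
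\end{proof}

For a loop at the central vertex of $\Theta_i$, replace each edge by the path \eqref{eq:edge}, and compose the maps $\theta_{\alpha\beta}$ for the successive steps. Backtracking cancels, so the result depends only on the class $w\in F$ of the loop. We denote it by $\gamma_i(w)\in\hn3$, for $i=1,2$. It can be computed from $w$, and
\[
\gamma_i(ww')=\gamma_i(w')\gamma_i(w).
\]

We now show that $w$ can be read off from other factorizations of $\gamma_i(w)$. Fix $i\in\{1,2\}$. A \emph{walk} is a sequence $(a_1,\ldots,a_n)$ of elements $a_j\in B_{c_j}$ such that
\[
a_j\cdots a_1\code{\beta^0_i}=\code{\beta^j}\ \text{ with }\beta^j\in D_i\quad(0\le j\le n),\qquad\beta^n=\beta_i^0.
\]
Its \emph{product} is $a_n\cdots a_1$. Consecutive points $\beta^j$ share a coordinate, by Lemma~\ref{lem:phase}. By \eqref{eq:near} we can join the vertices $\nu(\beta^j)$ in turn by paths of length at most $2$. The class in $F$ of the resulting loop does not depend on the paths chosen, and we call it the \emph{class} of the walk.

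\begin{lemma}\label{lem:walk}
A walk with product $\gamma_i(w)$ has class $w$.
\end{lemma}

\begin{proof}
The factors $\theta_{\alpha\beta}$ which define $\gamma_i(w)$ form a walk of class $w$, since $\nu$ takes only the values $v$ and $v'$ on the path \eqref{eq:edge}. So it suffices to show that the class of a walk depends only on its product.

By Proposition~\ref{prop:free}, two walks with the same product reduce to the same sequence by two operations: deleting a factor equal to $1$, and multiplying together two adjacent factors from the same $B_c$. Each operation turns a walk into a walk, and the first clearly preserves the class. In the second, three consecutive positions $\code{\beta^j}$ have the same $c$-pattern. By Lemma~\ref{lem:phase} and \eqref{eq:near}, their vertices form a triangle of perimeter at most $6$. This is null-homotopic, so omitting the middle vertex preserves the class.
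\end{proof}

\subsection{The token system}

For $i\in\{1,2\}$, call a pair $(\alpha,\beta)\in D_0\times D_i$ \emph{forbidden} if
\[
\operatorname{dist}\big(f_i(\nu(\alpha)),\nu(\beta)\big)>1.
\]
For each forbidden pair choose a path $P_{\alpha\beta}$ of distinct successive neighbours from $\alpha$ to $\beta$, all of whose interior points contain $\diamond$ in their first coordinate. To obtain one, add $\diamond$, make the other changes one at a time, and remove $\diamond$. The interior points lie in none of $D_0,D_1,D_2$.

There are three kinds of token. Those of the first two kinds are \emph{mobile}, and each has a \emph{domain} in the cube.
\begin{itemize}
\item There are three \emph{players} $t_0,t_1,t_2$, with domains $D_0,D_1,D_2$.
\item For each forbidden pair $(\alpha,\beta)$ there is a \emph{lock}. If $P_{\alpha\beta}$ has $q+1$ points, the lock consists of $q$ tokens, each with domain $P_{\alpha\beta}$.
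\item For each $\sigma$-orbit of positions there is one \emph{fixed token}, whose base position is a point of that orbit.
\end{itemize}

The modes are as follows.
\begin{itemize}
\item The mode $*$ belongs to all fixed tokens.
\item For each mobile token $t$ there is a mode $d_t$. It belongs to $t$, and to each fixed token whose orbit contains no $\code\alpha$ with $\alpha$ in the domain of $t$.
\item For each forbidden pair $(\alpha,\beta)\in D_0\times D_i$ there is a mode $m_{\alpha\beta}$. It belongs to $t_0$, to $t_i$, and to the tokens of the corresponding lock.
\item For $i=1,2$ there is a mode $o_i$, which belongs to $t_i$.
\end{itemize}
In addition, the three fixed tokens at the constant sequences have all modes. We identify the set of modes with a cyclic group in any way that makes $*$ the zero.

We say that a token is \emph{at $\alpha$} if its position is $\code\alpha$. Suppose that the fixed tokens are at their base positions and that each mobile token is at a point of its domain. Such a configuration is legal exactly when, for each forbidden pair, the mobile tokens with mode $m_{\alpha\beta}$ are at distinct points. In a legal configuration of this form, the tokens of a lock occupy all but one point of their path, and we call that point the \emph{gap}.

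In the base configuration, the player $t_i$ is at $\beta_i^0$. The tokens of the lock on $P_{\alpha\beta}$ are placed along the path in a fixed order, with the gap at $\alpha$ if $\alpha=\beta_0^0$, and at $\beta$ otherwise. This is legal, since the pairs $(\beta_0^0,\beta_i^0)$ are not forbidden. We have now defined a token system.

\begin{prop}\label{prop:puzzle}
Let $w_1,w_2\in F$. There is an admissible $\psi$ with $\psi^{[o_i]}=\gamma_i(w_i)$ for $i=1,2$ if and only if $(w_1,w_2)\in K$.
\end{prop}

We prove the two implications separately.

\begin{proof}[Proof of necessity]
Write $\psi=b_n\cdots b_1$ as in Theorem~\ref{thm:rigid}, and consider the legal configurations $(u_t^j)$ for $0\le j\le n$. The first and last are the base configuration, and the fixed tokens never move.

Let $t$ be mobile. Because of the mode $d_t$, the orbit of $u_t^j$ contains $\code\alpha$ for some $\alpha$ in the domain of $t$. The positions $u_t^{j-1}$ and $u_t^j$ have the same $c_j$-pattern. So Lemma~\ref{lem:phase} and induction on $j$ show that $t$ is always at a point of its domain, and that its consecutive points share a coordinate.

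Let $t_0$ be at $\alpha^j$ and $t_i$ at $\beta^j$ in the $j$th configuration, where $i\in\{1,2\}$. The pair $(\alpha^j,\beta^j)$ is not forbidden. For otherwise the two players and the $q$ tokens of its lock would be at $q+2$ distinct points of a path with $q+1$ points.

Using \eqref{eq:near}, join the vertices $\nu(\alpha^j)$ in turn by paths of length at most $2$. This gives a loop $\omega$ in $\Theta_0$, which does not depend on $i$. Join the vertices $\nu(\beta^j)$ in the same way, to get a loop $\omega_i$ in $\Theta_i$. For each $j$, the vertices $f_i(\nu(\alpha^j))$ and $\nu(\beta^j)$ are equal or adjacent. So $f_i\omega$ and $\omega_i$ differ by a succession of quadrilaterals of perimeter at most $2+1+2+1=6$. Hence $[\omega_i]=[f_i\omega]$.

On the other hand, $(b_1^{[o_i]},\ldots,b_n^{[o_i]})$ is a walk with product $\gamma_i(w_i)$ and class $[\omega_i]$. By Lemma~\ref{lem:walk}, $[\omega_i]=w_i$. Therefore $(w_1,w_2)=([f_1\omega],[f_2\omega])\in K$.
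\end{proof}

\begin{proof}[Proof of sufficiency]
A \emph{slide} passes from one legal configuration to another by moving a single mobile token $t$ from a point $\alpha$ to a neighbour $\beta$ in its domain. We associate with it the automorphism $\theta^{M_t}_{\alpha\beta}\in G$.

Any other token which shares a mode with $t$ lies in the orbit of neither $\code\alpha$ nor $\code\beta$, as both configurations are legal. So by Lemma~\ref{lem:swap} this automorphism has the following property, for every token $t'$ and every $m\in M_{t'}$:
\begin{equation}\label{eq:slide}
\text{it sends $(\text{old position of }t',\,m^\infty)$ to $(\text{new position of }t',\,m^\infty)$.}
\end{equation}

We first show that a sequence of slides from the base configuration back to itself has an admissible product $\psi$. By \eqref{eq:slide}, $\psi$ fixes $S$ pointwise. Let $(xw,yw')$ be a pair as in Lemma~\ref{lem:fibres}. We claim that the images of these two points have the same digit track after each slide.

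Suppose that this is so before a slide. Then the two points have the same sites, so their digits can become different only at a site where their modes differ. On the images of $x$ and $y$ no difference arises, by \eqref{eq:slide}. The only other index at which the modes can differ is that of the third letter of $w$, in the case $u_t=2^\infty$. The token $t$ is then fixed, so all but at most two of the digits before this index equal $2$. Such an index fails (S1) and is not a site. This proves the claim, and $\psi$ is admissible.

Next, suppose that a player is to move to a neighbour $\delta$ in its domain, and that after this move neither $(t_0,t_1)$ nor $(t_0,t_2)$ would be at a forbidden pair. Consider a lock whose path has $\delta$ as an end. No player is at $\delta$ yet, and no player is at the other end, since the two ends form a forbidden pair. So we can slide the tokens of this lock, one at a time, until its gap is at $\delta$. After doing this for every such lock, we can slide the player to $\delta$.

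Now let $(w_1,w_2)\in K$, and choose a loop $\omega$ in $\Theta_0$ with $[f_i\omega]=w_i$ for $i=1,2$. We follow $\omega$ one edge at a time. Suppose that $t_0$ is at $\hat v$, that $t_i$ is at $\widehat{f_i(v)}$ for $i=1,2$, and that the next edge leads from $v$ to $v'$. First move $t_0$ to $\hat v'$ along the path \eqref{eq:edge}. Then, for each $i$ with $f_i(v)\neq f_i(v')$, move $t_i$ to $\widehat{f_i(v')}$ along the corresponding path. If $t_0$ is at $\alpha$ and $t_i$ is at $\beta$ at any moment of this process, then $f_i(\nu(\alpha))$ and $\nu(\beta)$ both lie in $\{f_i(v),f_i(v')\}$. So no forbidden pair occurs, and by the previous paragraph all these moves can be made by slides.

At the end of $\omega$ the players are back at their base positions. Slides do not change the order of the tokens of a lock along its path. If a player is on that path, then the gap is at that player's point, as it was at the start. Otherwise we can slide the gap back to its original place. We have now returned to the base configuration, so the product $\psi$ of all the slides is admissible. The only mobile token with mode $o_i$ is $t_i$, and it has followed the loop $f_i\omega$. Hence $\psi^{[o_i]}=\gamma_i(w_i)$.
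\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the token system just constructed, put $Y(w)=Y_{(1,\gamma_2(w))}$. By Section~\ref{sec:sofic}, this is a mixing sofic shift over an alphabet independent of $w$, and a presentation of it can be computed from $w$.

By Proposition~\ref{prop:coding}, $Y(w)$ and $Y(w')$ are conjugate if and only if there is an admissible $\psi$ with
\[
\psi^{[o_1]}=1=\gamma_1(1),\qquad\psi^{[o_2]}=\gamma_2(w')\gamma_2(w)^{-1}=\gamma_2(w^{-1}w').
\]
By Proposition~\ref{prop:puzzle}, this holds if and only if $(1,w^{-1}w')\in K$, that is, if and only if $w=w'$ in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
The Novikov--Boone theorem provides a finitely presented group $\Gamma$ such that the halting problem is many-one reducible to the set of words which are trivial in $\Gamma$; see \cite[Chapter 12]{Rotman}. Take $Y_0=Y(1)$. By Theorem~\ref{thm:main}, conjugacy to $Y_0$ is $\Sigma^0_1$-hard.

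The problem lies in $\Sigma_1^0$ because one can enumerate pairs of local rules and test whether they define mutually inverse maps between the two shifts. This test involves only inclusions of regular languages and the inspection of finitely many blocks.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
For a one-sided subshift $Y$, let $Y^{(d)}$ be the set of labellings $\eta$ of the tree $\{1,\ldots,d\}^*$ such that $\ldots\eta(v11)\,\eta(v1)\,\eta(v)$ lies in $Y$ for every vertex $v$. It carries the shifts $\sigma_j$, given by $(\sigma_j\eta)(v)=\eta(jv)$. The maximal rays in direction $1$ partition the tree, and they are labelled independently. So applying a sliding block code along each ray turns factor maps into factor maps and conjugacies into conjugacies. In particular $Y^{(d)}$ is sofic when $Y$ is, and a presentation of it is computable from one of $Y$.

Each $Y(w)$ contains a constant sequence, namely $\pi(0^\infty,*^\infty)$. Hence $Y(w)^{(d)}$ contains a constant labelling $\eta_0$. For any such $\eta_0$, the set
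\[
\{\eta\in Y(w)^{(d)}:\sigma_j\sigma_1^n\eta=\eta_0\text{ for all }n\ge0\text{ and }2\le j\le d\},
\]
with the map $\sigma_1$, is conjugate to $Y(w)$. The constant labellings are the common fixed points of the $\sigma_j$. So a conjugacy from $Y(w)^{(d)}$ to $Y(w')^{(d)}$ carries this set onto a set of the same form, and gives a conjugacy from $Y(w)$ to $Y(w')$. Thus the two tree-shifts are conjugate exactly when $w=w'$ in $\Gamma$, and we take $\Gamma$ with unsolvable word problem.
\end{proof}

\end{document}
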